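\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{frem}[lemma]{Final remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\begin{center}
{\bf\LARGE Cotype, the Orlicz property and\\[2mm] maximal regularity in Banach spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
\noindent A Banach space has the Orlicz property if its finite sequences satisfy
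\[ \Big(\sum_k\|x_k\|^2\Big)^{1/2}\le c\max_{\eps_k=\pm1}\Big\|\sum_k\eps_kx_k\Big\| . \]
Talagrand showed that this is strictly weaker than cotype $2$, although the corresponding conditions agree for every exponent $q>2$. We prove that the Orlicz property is nevertheless a cotype condition. It is equivalent to
\[ \Big(\sum_k\dist\big(x_k,\spa\{x_l:l<k\}\big)^2\Big)^{1/2}\le c\,\E\Big\|\sum_k\eps_kx_k\Big\| . \]
From the proof we deduce that if $X$ is a UMD space and both $X$ and $X^*$ have the Orlicz property, then every bounded analytic semigroup on $X$ has maximal $L_p$-regularity. We then construct a UMD space of type $2$ with a basis which has the Orlicz property and is not isomorphic to a Hilbert space. Hence the Orlicz property cannot replace cotype $2$ in Kwapie\'n's theorem. Moreover, the theorem of Kalton and Lancien, which characterizes $\ell_2$ by maximal regularity among the spaces with an unconditional basis, extends neither to spaces with a basis nor to UMD spaces.
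\end{abstract}

\section*{Introduction}

The norms of the terms of an unconditionally convergent series in a Hilbert space are square summable. A Banach space in which this remains true is said to have the \emph{Orlicz property}. Equivalently, the inequality
\begin{equation}\label{orl}
\Big(\sum_k\|x_k\|^q\Big)^{1/q}\le c\max_{\eps_k=\pm1}\Big\|\sum_k\eps_kx_k\Big\|
\end{equation}
holds with $q=2$ for all finite sequences. If the maximum is replaced by the average over all signs, one obtains the definition of cotype $q$. Maurey and Pisier \cite{MP} proved that the two conditions have the same critical exponent, and Talagrand \cite{T1,T2} compared them for fixed $q$.

\begin{thm}[Talagrand]
For $2<q<\infty$, inequality \eqref{orl} is equivalent to cotype $q$. For $q=2$ it is not, even among symmetric sequence spaces.
\end{thm}

Junge \cite{J} saved a part of the equivalence at $q=2$: inequality \eqref{orl}, restricted to vectors of equal norm, characterizes weak cotype $2$. Our main theorem identifies the probabilistic counterpart of the full Orlicz property. For a gaussian vector $\gamma$, that is, a finite sum $\sum g_kx_k$, we write $\sigma(\gamma)=\sup_{\|f\|\le1}(\E f(\gamma)^2)^{1/2}$.

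\begin{thm}\label{main}
For a real Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[i)] $X$ has the Orlicz property.
\item[ii)] There is a constant $c_2$ such that all $x_1,\dots,x_n\in X$ satisfy
\[ \Big(\sum_k\dist\big(x_k,\spa\{x_l:l<k\}\big)^2\Big)^{1/2}\le c_2\,\E\Big\|\sum_k\eps_kx_k\Big\| . \]
\item[iii)] $X$ has weak cotype $2$, and there is a constant $c_3$ such that all independent gaussian vectors $\gamma_0,\dots,\gamma_m$ in $X$ satisfy
\[ \Big(\sum_j(\E\|\gamma_j\|)^2\Big)^{1/2}\le c_3\Big(\E\Big\|\sum_j\gamma_j\Big\|+\sum_j5^j\sigma(\gamma_j)\Big). \]
\end{enumerate}
\end{thm}

In particular, in a space with the Orlicz property every basic sequence satisfies the cotype $2$ inequality, with a constant controlled by its basis constant. An equal norm condition in the spirit of ii) characterizes weak cotype $2$, see Casazza and Nielsen \cite{CN}. Talagrand's problem on the cotype of operators, recently answered by Wu \cite{WU}, is a different question.

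The proof of Theorem \ref{main} has a consequence for evolution equations. A complex Banach space $X$ has the \emph{maximal regularity property} if for every generator $-A$ of a bounded analytic semigroup on $X$, and for $1<p<\infty$, the mild solution of $y'+Ay=f$, $y(0)=0$, satisfies
\[ \|y'\|_{L_p(\R_+;X)}+\|Ay\|_{L_p(\R_+;X)}\le C(A,p)\,\|f\|_{L_p(\R_+;X)} . \]
Hilbert spaces have this property by a theorem of de Simon \cite{DS}. The question of which other spaces have it goes back to Br\'ezis, see \cite{CL}. Spaces such as $\ell_\infty$ carry no unbounded generators at all \cite{LO}, so the question is of interest mainly in the presence of a basis or of the UMD property. The fundamental results are in \cite{KL1,KL2}.

\begin{thm}[Kalton, Lancien]
Let $X$ have the maximal regularity property. If $X$ has an unconditional basis, then it is isomorphic to a Hilbert space. If $X$ is a UMD space with a finite dimensional decomposition, then it is isomorphic to an $\ell_2$-sum of finite dimensional spaces.
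\end{thm}

This leaves the problem whether the word `unconditional' can be omitted; see \cite{FA} for a survey of the subject. To our knowledge no example other than Hilbert space has been found, either with a basis or with the UMD property. We show that the Orlicz property gives a sufficient condition.

\begin{thm}\label{mr}
Let $X$ be a Banach space of non-trivial type such that $X$ and $X^*$ have the Orlicz property.
\begin{enumerate}
\item[i)] Let $A$ be a closed operator such that $t+A$ is invertible for all $t>0$. If the set $\{t(t+A)^{-1}:t>0\}$ is bounded, then it is $R$-bounded.
\item[ii)] The partial sum projections of every Schauder decomposition of $X$ are $R$-bounded.
\item[iii)] If $X$ is a complex UMD space, then it has the maximal regularity property.
\end{enumerate}
\end{thm}

One might suspect that only Hilbert spaces satisfy these hypotheses. This is so for Banach lattices. It is also so if the Orlicz property is replaced by cotype $2$, by the theorems of Kwapie\'n \cite{KW} and Pisier \cite{P1}. Pisier did construct non-Hilbertian spaces which have cotype $2$ together with their duals, but such spaces have trivial type and fail the approximation property \cite{P2}. The suspicion is nevertheless wrong.

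\begin{thm}\label{ex}
Let $0<\alpha<\frac12$. There is a complex Banach space $X$ with a basis such that
\begin{enumerate}
\item[i)] $X$ has type $2$, the UMD property and the Orlicz property;
\item[ii)] for all large $n$, some $n$-dimensional subspace of $X$ has cotype $2$ constant at least $c(\log\log n)^\alpha$, and so $X$ is not isomorphic to a Hilbert space;
\item[iii)] $X$, all its closed subspaces, all their quotients, and the duals of all these spaces have the maximal regularity property.
\end{enumerate}
\end{thm}

By i), the finite sequences in this space satisfy
\[ c\min_{\eps_k=\pm1}\Big\|\sum_k\eps_kx_k\Big\|\le\Big(\sum_k\|x_k\|^2\Big)^{1/2}\le C\max_{\eps_k=\pm1}\Big\|\sum_k\eps_kx_k\Big\| . \]
Thus every normalized unconditional basic sequence in $X$, finite or infinite, is equivalent to an orthonormal one, with a constant depending only on its unconditional constant.

The three proofs use the same scale of dimensions, $w_j=2^{2^j}$. In Section 1 we cut a gaussian vector into independent pieces, the $j$-th of which accounts for the dimensions between $w_j$ and $w_{j+1}$. On a single piece weak cotype $2$ is as good as cotype $2$, and the Orlicz property gives a lower $\ell_2$-estimate for the sum of the pieces. In Section 2 we show that a resolvent family can raise a dimension only to a fixed power, so that distant pieces do not interact. In Section 3 we destroy cotype $2$ by means of vectors which live on many scales at once. This last idea comes from Talagrand's example. Since a lattice cannot satisfy Theorem \ref{ex}, we tie the scales together with a conditional basis of Hilbert space.

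\section*{Preliminaries}

The letters $c,C$ denote positive constants which may change from line to line. They may depend on the space and on other fixed data, but never on the number of vectors or on the index of a scale. We put
\[ w_j=2^{2^j}\qquad(j=0,1,\dots),\qquad\mbox{so that}\quad w_{j+1}=w_j^2 . \]
In Sections 1 and 2 a complex space is regarded as a real one, except where we speak of semigroups. This does not affect the Orlicz property, type, cotype or $R$-boundedness, in the space or in its dual. Independent random signs are denoted by $\eps_k$ and independent standard real gaussian variables by $g_k$. We use freely that the first and second moments of the norm of a Rademacher or gaussian sum are equivalent, and that $\E\|\sum\eps_kx_k\|\le\sqrt{\pi/2}\,\E\|\sum g_kx_k\|$; see \cite{LT}. Euclidean norms are written $|\cdot|$.

For an operator $u:\ell_2^N\to X$ let
\[ \ell(u)=\Big(\E\Big\|\sum_kg_kue_k\Big\|^2\Big)^{1/2},\qquad
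\pi_2(u)=\sup\Big\{\Big(\sum_i\|uh_i\|^2\Big)^{1/2}:\ \sum_ih_i\otimes h_i\le Id\Big\}. \]
Then $\|u\|\le\ell(u)$ and $\pi_2(u)\le(\rank u)^{1/2}\|u\|$, and $\ell(uW)\le\ell(u)\|W\|$ for operators $W$ between euclidean spaces. The approximation numbers of $u$ are
\[ a_k(u)=\min\{\|u_{|H}\|:\ \operatorname{codim}H<k\}. \]
The space $X$ has \emph{weak cotype $2$} if $a_k(u)\le Ck^{-1/2}\ell(u)$ for all $u$ and $k$.

A set $\T$ of operators on $X$ is \emph{$R$-bounded} if $\E\|\sum\eps_kT_kx_k\|\le C\,\E\|\sum\eps_kx_k\|$ for all finite choices of $T_k\in\T$ and $x_k\in X$. The space $X$ is a \emph{UMD space} if the martingale transforms by signs are uniformly bounded on $L_2(X)$. We need the following known results.

\begin{enumerate}
\item[(A)] $X$ has weak cotype $2$ if and only if there is a constant $c_0$ such that
\[ \sum_{k=1}^n\|x_k\|\le c_0\sqrt n\max_{\eps_k=\pm1}\Big\|\sum_{k=1}^n\eps_kx_k\Big\| \]
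for all $n$ and all $x_1,\dots,x_n\in X$. This is proved in \cite{J}, where the `only if' part builds on \cite{MAS}. The real case follows by complexification.
\item[(B)] Weak cotype $2$ implies cotype $3$ \cite[Chapter 10]{P3}. In a space of finite cotype, $\E\|\sum g_kx_k\|\le C\,\E\|\sum\eps_kx_k\|$ \cite{MP}.
\item[(C)] If $X$ has non-trivial type, then the Rademacher and gaussian projections are bounded on $L_2(X)$ \cite{P1,P3}. In particular,
\[ \ell(u)\le C\sup\Big\{\Big|\sum_k\langle ue_k,ve_k\rangle\Big|:\ v:\ell_2^N\to X^*,\ \ell(v)\le1\Big\}. \]
\item[(D)] If $X$ has non-trivial type and both $X$ and $X^*$ have weak cotype $2$, then $X$ is a weak Hilbert space. Weak Hilbert spaces are reflexive, and their class is closed under duals and ultrapowers \cite[Chapters 11, 12, 14]{P3}.
\item[(E)] Let $X$ be a UMD space and let $-A$ generate a bounded analytic semigroup on $X$. If the set $\{it(it+A)^{-1}:t\in\R,\ t\ne0\}$ is $R$-bounded, then the maximal regularity estimate holds for $A$ and all $1<p<\infty$ (Weis \cite{WE}).
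\end{enumerate}

\section{Proof of the main theorem}

We pass from the worst signs to random signs by an inequality of Gin\'e and Zinn \cite{GZ}.

\begin{lemma}\label{gz}
Let $Z_1,\dots,Z_k$ be independent, symmetric, integrable random vectors in a finite dimensional subspace of $X$. Then
\[ \E\max_{\eps_i=\pm1}\Big\|\sum_i\eps_iZ_i\Big\|\le\sup_{f\in B_{X^*}}\sum_i\E|f(Z_i)|+2\,\E\Big\|\sum_iZ_i\Big\| . \]
\end{lemma}

\pf The maximum equals $\sup_f\sum_i|f(Z_i)|$. Symmetrization and the contraction principle \cite[Theorem 4.12 and its proof]{LT} give
\[ \E\sup_f\sum_i\big(|f(Z_i)|-\E|f(Z_i)|\big)\le2\,\E\sup_f\sum_i\eps_i|f(Z_i)|\le2\,\E\sup_f\sum_i\eps_if(Z_i). \]
By symmetry the last expectation is $\E\|\sum Z_i\|$.\qed

The next lemma deals with a single scale. Its proof is a variant of the selection and regrouping procedure of \cite{T1}, which is also the basis of \cite{J}.

\begin{lemma}\label{window}
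Let $X$ have weak cotype $2$ and let $\delta>0$. There is a constant $C_\delta$ such that every $u:\ell_2^N\to X$ of rank at most $n$ satisfies
\[ \pi_2(u)\le C_\delta\big(\ell(u)+n^\delta\|u\|\big). \]
\end{lemma}

\pf After restricting $u$ to $(\ker u)^\perp$ we may assume $N\le n$. Let $h_i$ be finitely many non-zero vectors with $\sum h_i\otimes h_i\le Id$ and $S^2:=\sum\|uh_i\|^2>0$. Note that $\sum|h_i|^2\le n$. Put
\[ p_i=\frac12\Big(\frac{\|uh_i\|^2}{S^2}+\frac{|h_i|^2}{\sum_l|h_l|^2}\Big). \]
Choose $i$ with probability $p_i$, and let $\zeta$ be $h_i/\sqrt{p_i}$ multiplied by an independent random sign. Then
\[ \E\,\zeta\otimes\zeta\le Id,\qquad|\zeta|^2\le2n,\qquad\E\|u\zeta\|=\sum_i\sqrt{p_i}\,\|uh_i\|\ge S/\sqrt2 . \]
Let $\zeta_1,\zeta_2,\dots$ be independent copies of $\zeta$, and set
\[ Z^{(m)}=m^{-1/2}\sum_{i\le m}u\zeta_i,\qquad\phi(m)=\E\|Z^{(m)}\| . \]
We have $\E|f(Z^{(m)})|\le\|u\|$ for $f\in B_{X^*}$. Applying (A) and Lemma \ref{gz} to $k$ independent copies of $Z^{(m)}$, we get $k\phi(m)\le c_0\sqrt k\,\big(k\|u\|+2\sqrt k\,\phi(km)\big)$, that is,
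\[ \phi(m)\le2c_0\,\phi(km)+c_0\sqrt k\,\|u\| . \]
Take $k=\lceil n^{2\delta}\rceil$ and use this $r=\lceil1/\delta\rceil$ times. With $m=k^r\ge n^2$ we obtain
\[ S\le\sqrt2\,\phi(1)\le C_\delta\big(\phi(m)+n^\delta\|u\|\big). \]
It remains to bound $\phi(m)$. Let $\Gamma=m^{-1}\sum_{i\le m}\zeta_i\otimes\zeta_i$. The expected square of the Hilbert--Schmidt norm of $\Gamma-\E\Gamma$ is at most $\E|\zeta|^4/m\le4$, and hence $\E\|\Gamma\|\le3$. Since $\zeta$ is symmetric,
\[ \phi(m)\le\sqrt{\frac{\pi}{2m}}\;\E\Big\|\sum_{i\le m}g_iu\zeta_i\Big\|\le\sqrt{\frac\pi2}\;\ell(u)\,\E\|\Gamma\|^{1/2}\le3\,\ell(u). \]
This proves the lemma.\qed

\begin{lemma}\label{scales}
Let $X$ satisfy condition iii) of Theorem \ref{main}, and let $K,\eta>0$. Suppose that $u:\ell_2^N\to X$ has $\ell(u)\le K$, and that $Q_0,Q_1,\dots$ are orthogonal projections with mutually orthogonal ranges such that
\[ \rank Q_j\le w_{j+1}\qquad\mbox{and}\qquad\|uQ_j\|\le Kw_j^{-\eta}. \]
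Then $\sum_j\pi_2(uQ_j)^2\le C(X,K,\eta)$.
\end{lemma}

\pf Let $g=\sum g_ke_k$. The vectors $\gamma_j=uQ_jg$ are independent, $\sigma(\gamma_j)=\|uQ_j\|$ and $\E\|\sum\gamma_j\|\le K$. As $\sum5^jw_j^{-\eta}<\infty$, condition iii) gives $\sum\ell(uQ_j)^2\le C$. Lemma \ref{window} with $\delta=\eta/4$ gives
\[ \pi_2(uQ_j)\le C\big(\ell(uQ_j)+Kw_j^{-\eta/2}\big), \]
and the assertion follows.\qed

We turn to the implications of Theorem \ref{main}.\medskip

\noindent{\boldmath$i)\Rightarrow iii)$}\quad By the Cauchy--Schwarz inequality and (A), $X$ has weak cotype $2$. Jensen's inequality, the Orlicz property and Lemma \ref{gz} show that
\[ \Big(\sum_j(\E\|\gamma_j\|)^2\Big)^{1/2}\le\E\Big(\sum_j\|\gamma_j\|^2\Big)^{1/2}\le C\Big(\sum_j\sigma(\gamma_j)+2\,\E\Big\|\sum_j\gamma_j\Big\|\Big), \]
which is more than we need.\qed

\noindent{\boldmath$ii)\Rightarrow iii)$}\quad Let $u:\ell_2^N\to X$ and suppose that $a:=a_{2n-1}(u)>0$. For $k=n,n-1,\dots,1$ we choose a unit vector $h_k$ and a functional $f_k\in B_{X^*}$ with
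\[ f_k(uh_k)\ge a,\qquad\langle h_k,h_l\rangle=0\quad\mbox{and}\quad f_l(uh_k)=0\qquad(l>k). \]
This is possible because at most $2n-2$ linear conditions are imposed on $h_k$. The functional $f_k$ vanishes on $uh_1,\dots,uh_{k-1}$, so $uh_k$ has distance at least $a$ from their span. Now ii) gives $a\sqrt n\le C\ell(u)$. Thus $X$ has weak cotype $2$.

Given independent gaussian vectors $\gamma_j$, let $F_j=\spa\{\gamma_l:l<j\}$ and $d_j=\dist(\gamma_j,F_j)$. We condition on $\gamma_0,\dots,\gamma_{j-1}$. Since $\dim F_j\le j$, there is a set $\mathcal N\subset B_{X^*}$ of at most $5^j$ functionals such that $\|y\|\le2\max_{f\in\mathcal N}|f(y)|$ for $y\in F_j$. For a point $y\in F_j$ nearest to $\gamma_j$ this yields
\[ \|\gamma_j\|\le d_j+\|y\|\le3d_j+2\sum_{f\in\mathcal N}|f(\gamma_j)| . \]
Therefore $\E\|\gamma_j\|\le3\,\E d_j+2\cdot5^j\sigma(\gamma_j)$. By ii) and the symmetry of the $\gamma_j$,
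\[ \Big(\sum_j(\E d_j)^2\Big)^{1/2}\le\E\Big(\sum_jd_j^2\Big)^{1/2}\le c_2\,\E\Big\|\sum_j\gamma_j\Big\| . \]
These two estimates give iii).\qed

For the two remaining implications let $x_1,\dots,x_n\in X$ and define $u$ by $ue_k=x_k$. List the indices in order of decreasing $\|x_k\|$. Let $S_0$ consist of the first $w_1$ indices in this list. For $j\ge1$ let $S_j$ consist of those whose position lies in $(w_j,w_{j+1}]$.\medskip

\noindent{\boldmath$iii)\Rightarrow i)$}\quad Assume $\max_\eps\|\sum\eps_kx_k\|\le1$. Then $\ell(u)\le C$ by (B), and $\|x_k\|\le Cw_j^{-1/2}$ for $k\in S_j$ by (A). If $Q_j$ is the coordinate projection onto $\ell_2(S_j)$, then
\[ \|uQ_j\|^2=\sup_{f\in B_{X^*}}\sum_{k\in S_j}f(x_k)^2\le\max_{k\in S_j}\|x_k\|\ \sup_{f\in B_{X^*}}\sum_k|f(x_k)|\le Cw_j^{-1/2}. \]
By Lemma \ref{scales}, $\sum_k\|x_k\|^2\le\sum_j\pi_2(uQ_j)^2\le C$.\qed

\noindent{\boldmath$iii)\Rightarrow ii)$}\quad Put $d_k=\dist(x_k,\spa\{x_l:l<k\})$. By (B) it suffices to bound $\sum d_k^2$ when $\ell(u)\le1$. Since $X$ has cotype $3$,
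\begin{equation}\label{small}
d_k\le\|x_k\|\le Cw_j^{-1/3}\qquad(k\in S_j).
\end{equation}
Weak cotype $2$ allows us to write the identity of $\ell_2(S_j)$ as a sum $Q_j+Q_j'$ of orthogonal projections with
\[ \rank Q_j'\le w_j^{1/3}\qquad\mbox{and}\qquad\|uQ_j\|\le Cw_j^{-1/6}. \]
Lemma \ref{scales} gives $\sum_j\pi_2(uQ_j)^2\le C$.

We dispose of $Q_j'$ by means of a determinant. Fix $j$ and consider the contraction $D=Q_j+w_j^{-1}Q_j'$ on $\ell_2(S_j)$. Apply the Gram--Schmidt process to the vectors $D^{-1}e_k$, $k\in S_j$, in increasing order of $k$. This gives an orthonormal basis $(h_k)_{k\in S_j}$ with
\[ Dh_k\in\spa\{e_l:\ l\in S_j,\ l\le k\}. \]
The numbers $t_k=|\langle Dh_k,e_k\rangle|$ satisfy
\[ t_k\le1,\qquad\prod_{k\in S_j}t_k=\det D=w_j^{-\rank Q_j'},\qquad t_kd_k\le\|uDh_k\| . \]
So $t_k<\frac12$ for at most $2^jw_j^{1/3}$ indices. For these we use \eqref{small}, and obtain
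\[ \sum_{k\in S_j}d_k^2\le4\,\pi_2(uD)^2+C\,2^jw_j^{-1/3}. \]
Finally $\pi_2(uD)\le\pi_2(uQ_j)+w_j^{-5/6}$, so the sum over $j$ is bounded.\qed

This completes the proof of Theorem \ref{main}. We record two consequences for later use.

\begin{prop}\label{dec}
Let $X$ have the Orlicz property. Every $u:\ell_2^N\to X$ with $\ell(u)\le1$ is a finite sum $u=\sum_{j\ge0}u_j$ with
\[ \rank u_j\le w_{j+1},\qquad\|u_j\|\le Cw_j^{-1/2},\qquad\sum_j\pi_2(u_j)^2\le C , \]
and with $u_j=0$ whenever $j\ge1$ and $w_j>N$.
\end{prop}

\pf For $j\ge1$, weak cotype $2$ provides a subspace $F_j\subset\ell_2^N$ of dimension less than $w_j$ such that $u$ has norm at most $Cw_j^{-1/2}$ on $F_j^\perp$. If $w_j>N$ we take $F_j=\ell_2^N$. Put $G_0=\{0\}$ and $G_j=F_1+\dots+F_j$, and let $Q_j$ be the orthogonal projection onto $G_{j+1}\ominus G_j$. The operators $u_j=uQ_j$ satisfy the first two estimates. The third follows from Lemma \ref{scales}.\qed

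\begin{cor}\label{quot}
If $X$ has non-trivial type and the Orlicz property, then every quotient of $X$ has the Orlicz property.
\end{cor}

\pf Let $y_1,\dots,y_n$ lie in the quotient. Lift the function $\sum\eps_ky_k$ pointwise to $X$, at most doubling its norm, and apply the Rademacher projection. By (C) this gives liftings $x_k$ of $y_k$ with $\E\|\sum\eps_kx_k\|\le C\,\E\|\sum\eps_ky_k\|$. The quotient map does not increase the distances in condition ii). Hence ii) passes to the quotient.\qed

\section{Small orbits and maximal regularity}

We say that a bounded set $\T$ of operators on $X$ has \emph{small orbits} if there are $C,q>0$ such that, for every $x\in B_X$ and $0<\delta<1$, the set $\{Tx:T\in\T\}$ can be covered by $C\delta^{-q}$ balls of radius $\delta$. We write $\T^*=\{T^*:T\in\T\}$.

\begin{prop}\label{rb}
Let $X$ be as in Theorem \ref{mr}. If $\T$ and $\T^*$ have small orbits, then $\T$ is $R$-bounded.
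\end{prop}

\pf Let $M=\sup_{T\in\T}\|T\|$, and take the same exponent $q$ for $\T$ and $\T^*$. By (B) and (C) it suffices to prove
\[ \Big|\sum_{k=1}^N\langle T_kue_k,ve_k\rangle\Big|\le C \]
for all $T_k\in\T$ and all $u:\ell_2^N\to X$, $v:\ell_2^N\to X^*$ with $\ell(u),\ell(v)\le1$. Decompose $u=\sum u_j$ and $v=\sum v_l$ according to Proposition \ref{dec}, and put
\[ s_{jl}=\sum_k\langle T_ku_je_k,v_le_k\rangle . \]
The Cauchy--Schwarz inequality gives $|s_{jl}|\le M\pi_2(u_j)\pi_2(v_l)$. Fix an integer $D$ with $2^D\ge4(q+1)$. Then
\[ \sum_{|j-l|<D}|s_{jl}|\le2DM\Big(\sum_j\pi_2(u_j)^2\Big)^{1/2}\Big(\sum_l\pi_2(v_l)^2\Big)^{1/2}\le C . \]

Now let $l\ge j+D$. The range $E$ of $u_j$ has dimension at most $d=w_{j+1}$. Take an Auerbach basis of $E$ and cover the orbit of each basis vector by at most $C(2^ld)^q$ balls of radius $2^{-l}/d$. The centers of these balls span a subspace $F\subset X$ with
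\[ \dim F\le C\,2^{lq}w_{j+1}^{q+1}\le C\,2^{lq}w_l^{1/2}, \]
and $\dist(Tx,F)\le2^{-l}\|x\|$ for all $x\in E$ and $T\in\T$. Choose $y_k\in F$ with
\[ \|T_ku_je_k-y_k\|\le2^{-l}\|u_je_k\| . \]
In particular $\|y_k\|\le(M+1)\|u_je_k\|$. If $\rho:X^*\to F^*$ is the restriction map, then
\[ |s_{jl}|\le2^{-l}\pi_2(u_j)\pi_2(v_l)+(M+1)\,\pi_2(u_j)\,\pi_2(\rho v_l). \]
Here $\pi_2(\rho v_l)\le(\dim F)^{1/2}\|v_l\|\le C\,2^{lq/2}w_l^{-1/4}$. Consequently
\[ \sum_{l\ge j+D}|s_{jl}|\le C\sum_ll\,\big(2^{-l}+2^{lq/2}w_l^{-1/4}\big)\le C . \]
For $j\ge l+D$ we write $s_{jl}=\sum_k\langle u_je_k,T_k^*v_le_k\rangle$ and argue in the same way, using the orbits of $\T^*$ and the range of $v_l$.\qed

Resolvents behave roughly like an increasing family of projections. To make this precise, we call a commuting family $(P_a)_{a\in\R}$ of operators an \emph{approximate nest} if there is an $M\ge1$ such that
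\[ \|P_a\|\le M,\qquad\|P_b-P_a\|\le M(b-a),\qquad\|P_aP_b-P_a\|\le M2^{a-b}\qquad(a\le b). \]
The adjoints of an approximate nest again form one. The next lemma adapts the argument by which Gurarii and Gurarii \cite{GG} and James \cite{JA} obtained power type estimates for bases in superreflexive spaces.

\begin{lemma}\label{nest}
If all ultrapowers of $X$ are reflexive, then every approximate nest on $X$ has small orbits.
\end{lemma}

\pf For an interval $J=[a,b]$ put $\Delta_J=P_b-P_a$. For $r\ge0$ the definition gives
\begin{equation}\label{cut}
\|\Delta_JP_t-\Delta_J\|\le2M2^{-r}\quad(t\ge b+r),\qquad\|\Delta_JP_t\|\le2M2^{-r}\quad(t\le a-r).
\end{equation}

\emph{Step 1. There is an integer $L$ such that, for every $y\in X$ and any $L$ intervals at mutual distance at least $2L$, one of these intervals satisfies $\|\Delta_Jy\|\le\frac12\|y\|$.}

Suppose not. Then for each $L$ there are such intervals $J_1<\dots<J_L$, a unit vector $y$, and functionals $f_l$ with $\|f_l\|\le2$ and $f_l(\Delta_{J_l}y)=1$. Put
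\[ z_l^*=\Delta_{J_l}^*f_l,\qquad z_k=P_{t_k}y,\qquad\mbox{where }t_k=\max J_k+L . \]
Then $\|z_l^*\|\le4M$ and $\|z_k\|\le M$. By \eqref{cut}, $z_l^*(z_k)$ is within $4M2^{-L}$ of $1$ if $l\le k$, and within $4M2^{-L}$ of $0$ if $l>k$. Letting $L$ tend to infinity along a free ultrafilter, we obtain bounded sequences in an ultrapower of $X$ and in its dual with $z_l^*(z_k)=1$ for $l\le k$ and $z_l^*(z_k)=0$ for $l>k$. By reflexivity $(z_k)$ has a weak cluster point $z$, and $z_l^*(z)=1$ for every $l$. But $z$ lies in the closed span of the $z_k$, on which $z_l^*$ tends to $0$ pointwise. This is a contradiction.

\emph{Step 2. Let $r\ge L$ be an integer and $\|x\|\le1$. Among any $L^r$ intervals at mutual distance at least $4r$, one satisfies $\|\Delta_Jx\|\le10M2^{-r}$.}

Divide the intervals into $L$ consecutive groups of equal size, and enlarge the convex hull of each group by $r$ on both sides. The enlarged hulls are at mutual distance at least $2r$. By Step 1, one of them, say $K_1$, satisfies $\|\Delta_{K_1}x\|\le\frac12$. Repeat this within the selected group, with $\Delta_{K_1}x$ in place of $x$. After $r$ steps a single interval $J$ remains, and we have vectors $y_0=x$ and $y_i=\Delta_{K_i}y_{i-1}$ with $\|y_i\|\le2^{-i}$. Each $K_i$ contains the $r$-neighborhood of $J$, so \eqref{cut} gives $\|\Delta_J\Delta_{K_i}-\Delta_J\|\le4M2^{-r}$. Hence
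\[ \|\Delta_Jx\|\le\|\Delta_Jy_r\|+4M2^{-r}\sum_{i=1}^r\|y_{i-1}\|\le10M2^{-r}. \]

\emph{Step 3.} Let $\|x\|\le1$ and $0<\delta<1$. Put
\[ r=L+\lceil\log_2(10M/\delta)\rceil,\qquad m=\lceil4rM/\delta\rceil+1 . \]
Suppose that $a_1<\dots<a_\nu$ and that the points $P_{a_k}x$ are at mutual distance greater than $\delta$. Each interval $J=[a_k,a_{k+1}]$ satisfies $\|\Delta_Jx\|>\delta\ge10M2^{-r}$, and therefore has length at least $\delta/M$. If we keep only every $m$-th of these intervals, the remaining ones are at mutual distance at least $4r$. By Step 2 fewer than $L^r$ remain. Thus $\nu\le mL^r\le C\delta^{-q}$, with $C$ and $q$ depending only on $M$ and $L$. Since a maximal $\delta$-separated subset of the orbit is a $\delta$-net, the lemma follows.\qed

\noindent{\bf Proof of Theorem \ref{mr}:} By (A) and (D), all ultrapowers of $X$ and of $X^*$ are reflexive. Lemma \ref{nest} and Proposition \ref{rb} show that every approximate nest on $X$ is $R$-bounded.

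i) Let $R_t=t(t+A)^{-1}$ and suppose that $\|R_t\|\le M_0$. These operators commute. The resolvent equation gives, for $0<s<t$,
\[ R_sR_t-R_s=\frac{s}{t-s}\,(R_s-R_t),\qquad t\,\frac{d}{dt}R_t=R_t-R_t^2 . \]
For $t\ge2s$ the first expression has norm at most $4M_0s/t$. For $s\le t\le2s$ we use the trivial bound $M_0^2+M_0$. It follows that $P_a=R_{2^a}$ is an approximate nest with $M=4(M_0+1)^2$.

ii) Let $P_1,P_2,\dots$ be the partial sum projections. Put $P_n=0$ for $n\le0$ and interpolate linearly between the integers. The resulting family is commuting, bounded and Lipschitz, and $P_aP_b=P_a$ for $b\ge a+1$. So it is an approximate nest.

iii) If $-A$ generates a bounded analytic semigroup, then i) applies to $iA$ and to $-iA$. Hence the set in (E) is $R$-bounded.\qed

\section{A non-Hilbertian space of type 2 with the Orlicz property}

In this section the scalars are complex and $0<\alpha<\frac12$ is fixed. The construction has two ingredients.

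The first is Babenko's conditional basis of Hilbert space \cite{BA}. Let $B$ be the closed span of the functions $b_j(t)=e^{ijt}$, $j\ge0$, in the $L_2$-space of the probability measure on $[-\pi,\pi]$ with density proportional to $|t|^{-2\alpha}$. Then $\|b_j\|=1$. The Riesz projection is bounded for this weight \cite{BA}, and multiplication by $e^{it}$ is an isometry. Hence there is a constant $\beta$ with
\begin{equation}\label{tail}
\Big\|\sum_{j\ge l}\lambda_jb_j\Big\|\le\beta\,\Big\|\sum_{j\ge0}\lambda_jb_j\Big\|
\end{equation}
for all $l$ and all finitely supported $(\lambda_j)$. A sum of $m$ consecutive $b_j$ has modulus at least $m/2$ for $|t|\le1/m$. Therefore
\begin{equation}\label{bab}
\|b_{l+1}+\dots+b_{l+m}\|\ge c\,m^{\frac12+\alpha}.
\end{equation}

The second ingredient is a large family of almost orthogonal vectors on each scale. Let $H_j$ be the euclidean space of dimension $w_{j+6}$, and let $N_j=2^{w_j}$. There are unit vectors $f_{ij}\in H_j$, $1\le i\le N_j$, such that
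\begin{equation}\label{coh}
|\langle f_{ij},f_{i'j}\rangle|\le w_{j+4}^{-1}\qquad(i\ne i').
\end{equation}
Indeed, for independent normalized sign vectors, a given pair violates \eqref{coh} with probability at most $2\exp(-w_{j+4}^2/2)$, and there are fewer than $4^{w_j}/2$ pairs. Estimating the norm of a Gram matrix by its row sums, we get
\begin{equation}\label{bessel}
\sum_{i\in S}|\langle h,f_{ij}\rangle|^2\le2|h|^2\qquad(h\in H_j,\ \#S\le w_{j+4}).
\end{equation}

By an \emph{array} we mean a finitely supported family of scalars $y=(y_{ij})$, where $j\ge0$ and $1\le i\le N_j$. We put
\[ \|y\|_B=\Big(\sum_i\Big\|\sum_jy_{ij}b_j\Big\|^2\Big)^{1/2},\qquad
[y]_j=\max_{\#S\le w_j}\Big(\sum_{i\in S}|y_{ij}|^2\Big)^{1/2}. \]
The norm $\|\cdot\|_B$ is Hilbertian, and $[y]_j\le w_j^{1/2}\max_i|y_{ij}|$.

A \emph{chain of order $r$} is an increasing sequence $I=(I_j)_{j\ge0}$ of sets $I_j\subset\{1,\dots,N_j\}$ with $\#I_j\le w_{j+r}$. We denote by $y^I$ the array which agrees with $y$ where $i\in I_j$ and vanishes elsewhere.

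Let $X_0$ be the space of finitely supported sequences $x=(x_j)$ with $x_j\in H_j$. For $x\in X_0$ let $|x|=(\sum|x_j|^2)^{1/2}$, and let $\widehat x$ be the array $\widehat x_{ij}=\langle x_j,f_{ij}\rangle$. The space $X$ is the completion of $X_0$ under the norm
\[ \|x\|=|x|+\sup\big\{\|\widehat x^{\,I}\|_B:\ I\mbox{ a chain of order }0\big\}. \]
As in the Tsirelson space, a polynomial change in the admissible cardinalities only gives an equivalent norm. This is the content of part ii) of the next lemma.

\begin{lemma}\label{basic}
Let $x,x^1,\dots,x^n\in X_0$.
\begin{enumerate}
\item[i)] If $\widehat x=y+z$ for two arrays $y$ and $z$, then $\|x\|\le|x|+\beta\|y\|_B+\sum_j[z]_j$.
\item[ii)] If $I$ is a chain of order $4$, then $\|\widehat x^{\,I}\|_B\le3\|x\|$.
\item[iii)] There is a chain $I$ of order $4$ such that, whenever $i\notin I_j$,
\[ \Big(\sum_k|\langle x^k_j,f_{ij}\rangle|^2\Big)^{1/2}\le w_j^{-4}\Big(\sum_k|x^k_j|^2\Big)^{1/2}. \]
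\end{enumerate}
\end{lemma}

\pf i) Let $I$ be a chain of order $0$. For each $i$ the set $\{j:i\in I_j\}$ is empty or a half-line. Hence $\|y^I\|_B\le\beta\|y\|_B$ by \eqref{tail}. The triangle inequality over $j$ gives $\|z^I\|_B\le\sum_j[z]_j$.

ii) Put $J_j=I_{j-4}$ for $j\ge4$, and $J_j=\emptyset$ for $j<4$. Then $J$ is a chain of order $0$, and each $i$ belongs to $I_j\setminus J_j$ for at most four values of $j$. By \eqref{bessel},
\[ \|\widehat x^{\,I}-\widehat x^{\,J}\|_B^2\le4\sum_j\sum_{i\in I_j}|\widehat x_{ij}|^2\le8|x|^2 . \]
Thus $\|\widehat x^{\,I}\|_B\le\|\widehat x^{\,J}\|_B+3|x|\le3\|x\|$.

iii) Let $S_j$ be the set of those $i$ for which the inequality fails. Recall that $w_j^8=w_{j+3}$. Summing \eqref{bessel} over $k$, we see that a subset of $S_j$ with at most $w_{j+4}$ elements has in fact at most $2w_{j+3}$ elements. Since $2w_{j+3}<w_{j+4}$, this forces $\#S_j\le2w_{j+3}$. The sets $I_j=S_0\cup\dots\cup S_j$ have at most $4w_{j+3}\le w_{j+4}$ elements, and they form the required chain.\qed

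Type $2$ and the UMD property both follow from a transference principle.

\begin{prop}\label{transfer}
Let $T:L_2(\mu)\to L_2(\nu)$ be a contraction. Suppose that for all $N\ge4$ its extension to $\ell_\infty^N$-valued functions has norm at most $K(\log_2N)^2$. Then its extension to $X$-valued functions has norm at most $C(1+K)$. In particular, $X$ is a UMD space of type $2$.
\end{prop}

\pf Parts iii) and ii) of Lemma \ref{basic}, applied to a single vector $x\in X_0$, give a decomposition $\widehat x=y+z$ with
\[ \|y\|_B\le3\|x\|,\qquad\max_i|z_{ij}|\le w_j^{-4}\|x\| . \]
Let $\varphi$ be a simple function with values in $X_0$. Decomposing each of its values in this way, we get $\widehat\varphi=y+z$ for two simple functions $y$ and $z$ whose values are arrays. Since $T$ acts coordinatewise, $\widehat{T\varphi}=Ty+Tz$.

Now apply Lemma \ref{basic} i) pointwise and take $L_2$-norms. The operator $T$ is a contraction for the Hilbertian norms $|\cdot|$ and $\|\cdot\|_B$, and $\log_2N_j=w_j$. Therefore
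\[ \|T\varphi\|_{L_2(X)}\le\Big(1+3\beta+\sum_jw_j^{1/2}\cdot Kw_j^2\cdot w_j^{-4}\Big)\|\varphi\|_{L_2(X)} . \]
The series converges, and the first assertion follows by density.

For $p=\log_2N$ the space $\ell_\infty^N$ is $2$-isomorphic to $\ell_p^N$. The type $2$ constant of $\ell_p^N$ is at most $C\sqrt p$, so the hypothesis holds for the maps $T:\ell_2^n\to L_2$ given by $Te_k=\eps_k$. Martingale transforms by signs have norm at most $p-1$ on $L_p(\ell_p^N)$, by Burkholder's inequality and Fubini's theorem. Hence they have norm at most $Cp^2$ on $L_2(\ell_p^N)$ \cite[Theorem 4.2.3]{HNVW}. So the hypothesis holds for them as well, with a universal $K$.\qed

\begin{prop}\label{orlicz}
$X$ has the Orlicz property.
\end{prop}

\pf Let $x^1,\dots,x^n\in X_0$ satisfy $\max_\eps\|\sum\eps_kx^k\|\le1$. Take the chain $I$ of Lemma \ref{basic} iii), and put
\[ y^k=(\widehat{x^k})^I,\qquad\tau_{kj}=\big[\,\widehat{x^k}-y^k\big]_j . \]
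By Lemma \ref{basic} i),
\begin{equation}\label{three}
\|x^k\|\le|x^k|+\beta\|y^k\|_B+\sum_j\tau_{kj}.
\end{equation}
The chain $I$ is the same for all $k$. Hence the parallelogram identity and Lemma \ref{basic} ii) give
\[ \sum_k|x^k|^2\le1,\qquad\sum_k\|y^k\|_B^2=\E\Big\|\sum_k\eps_ky^k\Big\|_B^2\le9 . \]

It remains to treat the last term in \eqref{three}. By the choice of $I$ we have $\tau_{kj}\le w_j^{1/2}w_j^{-4}$, and by \eqref{bessel} we have $\tau_{kj}\le\sqrt2\,|x^k_j|$. Each of the $2w_{j+6}$ real coordinates of $H_j$ defines a real functional $f$ of norm at most one on $X$, and so $\sum_k|f(x^k)|\le1$. It follows that $\sum_k|x_j^k|\le2w_{j+6}$. Altogether,
\[ \sum_{k,j}\tau_{kj}^2\le2,\qquad\max_k\tau_{kj}\le w_j^{-3},\qquad\sum_k\tau_{kj}\le3w_{j+6}. \]
We expand
\[ \sum_k\Big(\sum_j\tau_{kj}\Big)^2=\sum_{j,l}\sum_k\tau_{kj}\tau_{kl}. \]
By the first of the three estimates, the pairs with $|j-l|\le5$ contribute at most $22$. For $l\ge j+6$ the other two give $\sum_k\tau_{kj}\tau_{kl}\le3w_l^{-2}$. So the whole sum is at most $22+6\sum_ll\,w_l^{-2}$. With \eqref{three} this proves $\sum_k\|x^k\|^2\le C$.\qed

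\begin{prop}\label{nocot}
Let $m\ge4$ and $n=w_{2m+5}$. There are $x^1,\dots,x^n\in X$ with
\[ \|x^k\|\ge c\,m^{\frac12+\alpha}\quad(1\le k\le n)\qquad\mbox{and}\qquad\E\Big\|\sum_k\eps_kx^k\Big\|\le C\sqrt{nm}. \]
\end{prop}

\pf Since $2m+5\le2^m$, we have $n\le N_m$. So we may define $x^k_j=f_{kj}$ for $m<j\le2m$, and $x^k_j=0$ otherwise. Testing $x^k$ on the chain with $I_j=\emptyset$ for $j\le m$ and $I_j=\{k\}$ for $j>m$, we obtain the first estimate from \eqref{bab}.

Let $x=\sum_k\eps_kx^k$. Then $\E|x|^2=nm$. For $m<j\le2m$ the entry $\widehat x_{ij}$ is a scalar Rademacher sum. By \eqref{coh} its variance is at most
\[ 1+n\,w_{j+4}^{-2}\le2n\,w_{j+4}^{-2}, \]
because $n\ge w_{j+5}$. The usual bound for the maximum of $N_j$ subgaussian variables gives
\[ \E[\widehat x]_j\le w_j^{1/2}\,\E\max_i|\widehat x_{ij}|\le C\,w_j\,w_{j+4}^{-1}\sqrt n . \]
The sum of these bounds over $j$ is at most $C\sqrt n$. Lemma \ref{basic} i) with $y=0$ now yields $\E\|x\|\le\sqrt{nm}+C\sqrt n$.\qed

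\noindent{\bf Proof of Theorem \ref{ex}:} A chain remains a chain if its first sets are replaced by the empty set. Hence deleting the first blocks $x_0,\dots,x_l$ of a vector does not increase its norm, and $(H_j)$ is a Schauder decomposition of $X$. By \eqref{bessel}, $|h|\le\|h\|\le3|h|$ for $h\in H_j$. Therefore orthonormal bases of $H_0,H_1,\dots$, written one after the other, form a basis of $X$.

Part i) is contained in Propositions \ref{transfer} and \ref{orlicz}.

For ii), given a large $n$, take the largest $m$ with $w_{2m+5}\le n$. Then $m\ge c\log\log n$. Any $n$-dimensional subspace which contains the vectors of Proposition \ref{nocot} has cotype $2$ constant at least $c\,m^\alpha$.

For iii), let $Z$ be a quotient of a closed subspace of $X$. It is a UMD space of type $2$, and it has the Orlicz property by Corollary \ref{quot}. Its dual is a UMD space of cotype $2$, and so has the Orlicz property too. UMD spaces are reflexive and have non-trivial type. Thus Theorem \ref{mr} applies to $Z$ and to $Z^*$.\qed

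\begin{frem}\rm
\begin{enumerate}
\item The exponent $\alpha$ in Theorem \ref{ex} cannot exceed $\frac12$. For an operator of rank $n$, the decomposition of Proposition \ref{dec} needs only $O(\log\log n)$ terms, and the Cauchy--Schwarz inequality gives $\pi_2(u)\le C(\log\log n)^{1/2}\ell(u)$. Since $X$ has weak cotype $2$, part ii) of Theorem \ref{ex} also rules out the estimate of the cotype $2$ constant by arbitrary iterated logarithms which is asked for at the end of \cite{J}.
\item According to the preprint \cite{OA}, a space with the approximation property has non-trivial type as soon as it and its dual have finite cotype. For such spaces the assumption on the type in Theorem \ref{mr} is then redundant. We have not used this result.
\item Theorem \ref{mr} gives a sufficient condition only. We do not know whether a UMD space with a basis and the maximal regularity property must have the Orlicz property.
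\end{enumerate}
\end{frem}

\bigskip
\noindent 2020 Mathematics Subject Classification: Primary 46B07; Secondary 46B09, 46C15, 47D06.

\end{document}
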